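\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\title[Eventual stability in projective space]{Galois orbits of preimages and eventual stability in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\avg}{\operatorname*{avg}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

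\begin{document}
\begin{abstract}
Let $f$ be an endomorphism of complex projective space which is not post-critically finite, and let $V$ be a subvariety of positive dimension lying in no proper periodic subvariety. We prove that the number of irreducible components of $f^{-n}(V)$ is bounded, unless an iterate of $f$ preserves a fibration on a finite cover, in which case the conclusion fails for some $V$. Thus, outside these exceptions, the iterated preimages of a non-constant point over a function field eventually have the largest possible degree at every step.
\end{abstract}

\maketitle

One of the basic facts of Kummer theory is that if $K$ is the function field of a complex variety, and $u_1,\dots,u_N\in K^*$ are multiplicatively independent modulo constants, then
\[\big[K\big(u_1^{1/d^n},\dots,u_N^{1/d^n}\big):K\big]\gg d^{Nn}.\]
Geometrically, if a subvariety of $\GG_m^N$ lies in no coset of a proper subtorus, then its preimages under $z\mapsto z^{d^n}$ have boundedly many components. Ingram \cite{ingram} used a non-archimedean B\"ottcher coordinate to bring Kummer theory to bear on polynomials in one variable. Given a suitable place of good reduction at which the base point escapes, he showed that iterated preimages eventually have maximal degree, and that preimage curves have boundedly many components. He also raised the possibility of understanding the Galois action on preimages in higher dimension. Boundedness of the number of components is now called \emph{eventual stability} \cite{joneslevy}. The survey \cite[\S 19]{survey} extends the notion to subvarieties, and suggests that it should commonly hold over an algebraically closed field once the dimension is positive; see also Question~19.10 there.

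Our aim is to prove a sharp form of this expectation, in every dimension, for all maps which are not post-critically finite. Throughout, $f:\PP^N\to\PP^N$ is a morphism over $\CC$ given by forms of degree $d\geq 2$, with $N\geq 2$. Subvarieties are closed and irreducible, and $V$ is \emph{eventually stable} if the number of irreducible components of $f^{-n}(V)$ is bounded as $n\to\infty$. We recall that $f$ is \emph{post-critically finite} if each component of its critical divisor is preperiodic.

The role of cosets will be played by the fibres of invariant fibrations. Say that $f$ is \emph{virtually fibred} if there are dominant rational maps
\[\pi:X\dashrightarrow\PP^N,\qquad p:X\dashrightarrow B,\qquad g:X\dashrightarrow X,\qquad \bar g:B\dashrightarrow B,\]
with $0<\dim B<\dim X=N$, such that $p\circ g=\bar g\circ p$ and $\pi\circ g=f^j\circ\pi$ for some $j\geq 1$. Equivalently, $(f^j)^*$ extends to an endomorphism of a finite extension of $\CC(\PP^N)$ which maps into itself a subfield of transcendence degree strictly between $0$ and $N$.

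\begin{theorem}\label{th:main}
If $f$ is not post-critically finite, then the following are equivalent.
\begin{enumerate}
\item[(a)] The map $f$ is not virtually fibred.
\item[(b)] Every subvariety of positive dimension which lies in no proper periodic subvariety is eventually stable.
\end{enumerate}
\end{theorem}

Nothing is assumed about the singularities of the subvariety, or about the way it meets the post-critical set. Some condition on periodic subvarieties is needed already for $z\mapsto z^d$. We do not know whether the theorem extends to post-critically finite maps, but these lie in a proper Zariski closed subset of the space of endomorphisms, by a theorem of Gauthier, Taflin, and Vigny \cite{gtv}.

Earlier work on eventual stability has mostly concerned points of $\PP^1$, under local hypotheses \cite{ingram, joneslevy} or for special families such as unicritical polynomials \cite{bdght}. Our results say nothing about points over number fields, where the general problem remains open (and where the original conjecture needs a correction for power maps \cite{tuckerzhu}). Nearer to the geometry below are the work of Ji and Xie \cite{jixie} on the genus and gonality of preimage curves in non-isotrivial families, and that of Zhong \cite{zhong} on polynomial maps of the plane with many periodic curves. To our knowledge, statement (b) was not previously known for any $f$.

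The proof has two halves. A \emph{branch} is a sequence $(V_n)_{n\geq 0}$ of subvarieties with $f(V_{n+1})=V_n$. If these have dimension $r$, then $f^n:V_n\to V_0$ has degree
\begin{equation}\label{eq:degree}
\deg(V_n/V_0)=d^{rn}\deg (V_n)/\deg (V_0).
\end{equation}
Each step has degree at most $d^N$. So either all but finitely many steps have degree $d^N$, or $\deg(V_n/V_0)=o(d^{Nn})$, in which case we call the branch \emph{thin}. For a subvariety $W$ of dimension $s\geq 1$, with normalization $\overline{W}$ and hyperplane class $H$, put
\[\omega(W)=(K_{\overline W}\cdot H^{s-1})/(H^s).\]
For a curve, $\omega(W)\leq 0$ means that the geometric genus is at most $1$.

\begin{theorem}\label{th:thin}
Let $f$ be arbitrary, and let $(V_n)$ be a thin branch of positive dimension. Then there is a branch $(W_n)$ with $V_n\subseteq W_n\neq\PP^N$ and $\omega(W_n)\leq 0$ for all $n$.
\end{theorem}

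In particular, a hypersurface with $\omega>0$ is eventually stable for every $f$. The harder half is to rule out the branches produced by Theorem~\ref{th:thin}.

\begin{theorem}\label{th:flat}
Suppose that $f$ is neither post-critically finite nor virtually fibred. If $(W_n)$ is a branch with $0<\dim W_n<N$ and $\omega(W_n)\leq 0$ for all $n$, then $W_0$ lies in a proper periodic subvariety.
\end{theorem}

We record three consequences. The first is the analogue of the Kummer bound above, and of Ingram's result on the degrees of preimages.

\begin{corollary}\label{cor:galois}
Let $f$ be as in Theorem~\ref{th:flat}, let $K/\CC$ be finitely generated, and let $P_0\in\PP^N(K)$ be a non-constant point on no proper periodic subvariety of $\PP^N_\CC$. If $f(P_{n+1})=P_n$ for all $n$, then $[K(P_{n+1}):K(P_n)]=d^N$ for all large $n$.
\end{corollary}

For a very general map there are no exceptions at all.

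\begin{corollary}\label{cor:generic}
If the coefficients of $f$ are algebraically independent over $\QQ$, then every subvariety of positive dimension is eventually stable.
\end{corollary}

Ingram's study of preimage curves was motivated by the uniform bound on rational preimages in \cite{7auth}. We obtain such a bound as the base point moves along a curve.

\begin{corollary}\label{cor:rational}
Let $f$ be as in Theorem~\ref{th:flat}, and let $C\subseteq\PP^N$ be a curve in no proper periodic subvariety, both defined over a number field $K$. Then the size of $\bigcup_{n\geq 0}f^{-n}(P)\cap\PP^N(K)$ is bounded independently of $P\in C(K)$.
\end{corollary}

\section{Proof of Theorem~\ref{th:thin}}

We use three standard properties of the multiplier ideals of a non-zero ideal sheaf $\mathfrak a$ on $\PP^N$; see \cite[Chapter~9]{laz}. Here a divisorial valuation is a positive multiple of the order of vanishing along a prime divisor on a birational model, and $A(v)$ is its log discrepancy, which is homogeneous in $v$.
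\begin{enumerate}
\item[(J1)] The ideal $\cJ(\mathfrak a^\lambda)$ is defined by the conditions $v(\cdot)>\lambda v(\mathfrak a)-A(v)$, for all divisorial $v$.
\item[(J2)] If $\mathfrak a$ is generated by forms of degree $a$, then $\cJ(\mathfrak a^\lambda)$ is generated by forms of degree $b$, for any integer $b\geq\lambda a$. (This is Nadel vanishing combined with Castelnuovo--Mumford regularity.)
\item[(J3)] We have $\cJ(\mathfrak a^{l\lambda})\subseteq\cJ(\mathfrak a^\lambda)^l$ for all integers $l\geq 1$.
\end{enumerate}

\begin{lemma}\label{lem:genus}
Let $W\neq\PP^N$ be a positive-dimensional irreducible component of the zero set of some forms of degree $a$. Then $\omega(W)\leq N^2a$.
\end{lemma}

\begin{proof}
Let $W$ have dimension $s$ and codimension $c$, let $\mathfrak a$ be generated by the forms, and let $\lambda\leq c$ be its log canonical threshold at the generic point of $W$. At that point $\cJ(\mathfrak a^\lambda)$ is the ideal of $W$, by (J1). By (J2) there are forms $F_1,\dots,F_c$ of degree $ca$ which vanish on $W$ and have independent differentials at its generic point.

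Cutting with $s-1$ general hyperplanes gives an integral curve $C\subseteq\PP^{c+1}$, and $K_{\overline W}\cdot H^{s-1}\leq\deg K_{\overline C}$ by Bertini and adjunction. In affine coordinates $(z,y_1,\dots,y_c)$, the Poincar\'e residue
\[dz/\det(\partial F_i/\partial y_j)\]
defines a non-zero rational section of $K_{\overline C}\otimes\cO(c+2-c^2a)$. It suffices to show that this section has no zeros, since then $\deg K_{\overline C}\leq c^2a\deg W$.

Near a given point of $\overline C$, choose coordinates and a local parameter $t$ so that $z=t^m$ and $y=y(t)$. Write
\[F_i(z,y)-F_i(z,y')=\sum_j a_{ij}(z,y,y')(y_j-y'_j),\]
and put $\Delta(t,t')=\det\big(a_{ij}(t^m,y(t),y(t'))\big)$. If $\zeta\neq 1$ is an $m$th root of unity, then $y(t)-y(\zeta t)$ is a non-zero vector killed by the matrix at $t'=\zeta t$, so $t'-\zeta t$ divides $\Delta$. Hence $\det(\partial F_i/\partial y_j)=\Delta(t,t)$ is divisible by $t^{m-1}$, while $dz=mt^{m-1}dt$.
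\end{proof}

We now look for a gap among the degrees of the equations of $V_n$, in the spirit of \cite{chardinphilippon}.

\begin{proof}[Proof of Theorem~\ref{th:thin}]
For $n\geq m$, let $B_{m,n}$ be the common zero set of the forms of degree $d^{n-m}$ which vanish on $V_n$. Then
\[B_{m,n}\subseteq B_{m+1,n}\qquad\text{and}\qquad f(B_{m,n+1})\subseteq B_{m,n}.\]
Let $s(m,n)$ be the largest dimension of a component of $B_{m,n}$ containing $V_n$. It is non-increasing in $n$ and non-decreasing in $m$. So there are $s$ and $m_0$ such that, for each $m\geq m_0$, we have $s(m,n)=s$ for all large $n$.

Suppose that $s=N$. Then no non-zero form of degree $t=d^{n-m_0}$ vanishes on $V_n$. With $r=\dim V_n$, Chardin's bound on Hilbert functions \cite{chardin} gives $\binom{t+N}{N}\leq\deg(V_n)\binom{t+r}{r}$. By \eqref{eq:degree} this contradicts thinness, so $s<N$.

For large $n$, the $s$-dimensional components of $B_{m_0,n}$ containing $V_n$ form an inverse system of non-empty finite sets under $f$. Choose an element of its limit, and extend it to small $n$ by taking images. This is a branch $(W_n)$ with $V_n\subseteq W_n$. For $m\geq m_0$ and $n$ large, $W_n$ lies in $B_{m,n}$ and has dimension $s(m,n)$, so it is a component of $B_{m,n}$. The ramification formula and Lemma~\ref{lem:genus} now give, for fixed $j$,
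\[d^{n-j}\omega(W_j)\leq\omega(W_n)\leq N^2d^{n-m}.\]
Since $m$ is arbitrary, $\omega(W_j)\leq 0$.
\end{proof}

\section{Proof of Theorem~\ref{th:flat}}

In this section $f$ is neither post-critically finite nor virtually fibred. We first show that $f$ preserves no differential equation. A counterexample $(W_n)$ therefore has Zariski dense jets, and this yields an inequality of Vojta type for it. The inequality forces Galois conjugates of the generic point of $W_n$ to meet a wandering critical divisor in nearly the same way, and that leaves room for only boundedly many conjugates.

Slopes of torsion-free sheaves on a normal projective variety are taken with respect to an ample class. We use freely that Harder--Narasimhan filtrations commute with finite pull-back, and that $\mu_{\max}$ is additive on tensor products \cite[\S\S 3.1--3.2]{hl}.

Fix a component $Z$ of the critical divisor which is not preperiodic. Let $X$ be a normal variety, finite and surjective over $\PP^N$, and let $g:X\to X$ lift an iterate of $f$. The forward images of $Z$ are distinct, as are the terms of any branch above $Z$. We therefore have the following.
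\begin{itemize}
\item[$(*)$] For any dense open $U\subseteq X$, there are $i\geq 1$ and a prime divisor $E$ such that both $E$ and $g^i(E)$ meet $U$, and $g^i$ is ramified along $E$.
\end{itemize}
At a general point of $E$ there are local coordinates in which $g^i$ is the map $(z_1,\dots,z_N)\mapsto(z_1^e,z_2,\dots,z_N)$, with $e\geq 2$.

\begin{lemma}\label{lem:distribution}
No saturated subsheaf $\cF\subseteq T_X$ of rank strictly between $0$ and $N$ is preserved by the derivative of $g$.
\end{lemma}

\begin{proof}
Take such an $\cF$ of minimal rank. The rational functions killed by $\cF$ form a $g^*$-stable field of transcendence degree less than $N$. As $f$ is not virtually fibred, they are all constant.

It follows, by the classical argument of Darboux and Jouanolou, that $\cF$ is tangent to only finitely many prime divisors. Indeed, if there were infinitely many, then on a resolution of $X$ the closed $1$-forms with logarithmic poles along them would form a space of infinite dimension. Their restrictions to $\cF$ lie in the finite-dimensional space $\Hom(\cF,\cO)$, so an infinite-dimensional space of closed forms vanishes on $\cF$. In this space there is a relation $\alpha=\sum u_j\alpha_j$, with the $\alpha_j$ independent over $\CC(X)$ and some $u_j$ non-constant. Contracting $\sum du_j\wedge\alpha_j=0$ with $\cF$ shows that $\cF$ kills every $u_j$, which is impossible.

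Let $\beta:\cF\to\mathcal{H}om(\cF,T_X/\cF)$ be induced by the Lie bracket. Use $(*)$ to choose $E$ so that $\beta$ has its generic rank along $E$, and $\cF$ is not tangent to $g^i(E)$. At a general point of $E$, the image of $dg^i$ is the tangent space of $g^i(E)$. Hence $dg^i$ induces an isomorphism on $T_X/\cF$, and its kernel $\ell$ lies in $\cF$. Since $dg^i$ is compatible with $\beta$, we get $\beta(\ell)=0$. So $\ker\beta$ is a non-zero invariant subsheaf, and by minimality $\cF$ is a foliation.

Pull-back by $g$ multiplies $H$, and hence all slopes, by some $q>1$. The map $\det\cF\to g^{i*}\det\cF$ vanishes along $E$, so $\deg\cF<q^i\deg\cF$, and $\deg\cF>0$. The part $\cF^+$ of the Harder--Narasimhan filtration with positive slopes is thus non-zero. It is invariant, because it has no non-zero map to $g^*(\cF/\cF^+)$, and so $\cF^+=\cF$. But a foliation with $\mu_{\min}>0$ has algebraic leaves (see \cite{bm} and \cite[Theorem~1.1]{cp}), and hence kills a non-constant rational function. This is a contradiction.
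\end{proof}

Fix $0<s<N$, and let $J^m\to\PP^N$ be the bundle of $m$-jets of smooth $s$-dimensional germs, with $J^0=\PP^N$. The map $f$ acts on $J^m$ wherever it is \'etale. The next lemma is in effect a computation of the Galois groupoid of $f$, in the sense of Malgrange; compare \cite{casale} for $N=1$.

\begin{lemma}\label{lem:jets}
If a subvariety $\cZ\subseteq J^m$ dominates $\PP^N$ and is mapped into itself by an iterate $g$ of $f$, then $\cZ=J^m$.
\end{lemma}

\begin{proof}
Pulling back to higher jets, we may assume that $m\geq 2$. For general $x$, the fibres $\cZ_x$ and $\cZ_{g(x)}$ have the same pure dimension and the same number of components, so $g$ carries one onto the other. Fix a very general point $x_0$, and use a chart to identify $\cZ_{x_0}$ with a closed set $\Xi$ of jets at $0\in\CC^N$. Let $G$ be the stabilizer of $\Xi$ in the group of $m$-jets of automorphisms of $(\CC^N,0)$. We will show that $G$ is transitive on jets of $s$-dimensional germs, which proves the lemma.

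Let $\cP$ be the set of $m$-jets of charts $(\CC^N,0)\to(\PP^N,x)$ carrying $\Xi$ onto $\cZ_x$. It is constructible, and its image in $\PP^N$ contains the backward orbit of $x_0$, which is Zariski dense by B\'ezout's theorem. So over a dense open set $U$, it is a principal $G$-bundle preserved by $g$.

Let $G_1\subseteq\GL_N$ be the group of linear parts of the identity component $G^0$. Some component of the finite cover $\cP/G^0\to U$ is fixed by an iterate of $g$, which then lifts to the normalization $X$ of $\PP^N$ in that component. A $G_1$-invariant subspace of $\CC^N$ defines an invariant subsheaf of $T_X$. By Lemma~\ref{lem:distribution}, the group $G_1$ is irreducible, and in particular reductive.

Apply $(*)$ to $U$, and restrict $dg^i$ to an arc transverse to $E$, using local sections of $\cP$ at the source and target. After multiplying by a constant, we get an element of $G_1(\CC(\!(t)\!))$ with elementary divisors $t^{e-1},1,\dots,1$. By the Cartan decomposition, $G_1$ has a cocharacter with weights $e-1,0,\dots,0$. Its Lie algebra thus contains the projection onto a line $\ell$ along a hyperplane $\ell'$, and is graded by this projection. Let $\mathfrak n\subseteq\Hom(\ell,\ell')$ be the corresponding graded piece. Then $\ell+\mathfrak n\ell$ is invariant, so $\mathfrak n=\Hom(\ell,\ell')$. Dually, the Lie algebra contains $\Hom(\ell',\ell)$, and so $G_1=\GL_N$.

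By conjugacy of Levi subgroups, we may change the chart at $x_0$ so that $G\supseteq\GL_N$. The Lie algebra of $G$ is then $\bigoplus_{j=1}^m\mathfrak g_j$, where $\mathfrak g_j$ consists of vector fields with coefficients homogeneous of degree $j$. The space of all such fields is the sum of two non-isomorphic irreducible $\GL_N$-modules: the divergence-free fields $\mathfrak s_j$, and the multiples of the Euler field.

Suppose that $\mathfrak s_2\not\subseteq\mathfrak g_2$. Then the $2$-jets in $G$ have the form $w\mapsto Aw+l(w)Aw$, with $l$ a linear form. Work in coordinates where $g^i=(z_1^e,z_2,\dots,z_N)$, and put $A=dg^i$. Near the source and target, $\cP$ has holomorphic sections with $2$-jets $w\mapsto z+w+Q_z(w)$ and $w\mapsto z'+w+Q'_{z'}(w)$. Invariance of $\cP$ says that, for $z_1\neq 0$ and $z'=g^i(z)$,
\[\tfrac12A^{-1}d^2g^i(w,w)+Q_z(w)-A^{-1}Q'_{z'}(Aw)=l_z(w)w.\]
On the right, the coefficient of $w_1^2$ in the first entry equals that of $w_1w_2$ in the second. On the left, the former is $(e-1)/2z_1$ plus a holomorphic function, and the latter is holomorphic. This contradiction shows that $\mathfrak s_2\subseteq\mathfrak g_2$.

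Since $[w_2^2\partial_1,w_1^j\partial_2]\neq 0$, induction gives $\mathfrak s_j\subseteq\mathfrak g_j$ for all $j\leq m$. So $G$ contains $\GL_N$ and all jets $(u,v)\mapsto(u,v+\varphi(u))$, with $u\in\CC^s$, $v\in\CC^{N-s}$, and $\varphi(0)=0$. These generate a transitive group.
\end{proof}

For the rest of the section, suppose that $(W_n)$ is a counterexample to Theorem~\ref{th:flat}, of dimension $s$. We work over a countable algebraically closed field $k\subseteq\CC$ over which $f$ and all the $W_n$ are defined. Let $F=k(W_0)$, and choose generic points $x_n\in\PP^N(\overline F)$ of $W_n$ with $f(x_{n+1})=x_n$.

For $L/F$ finite, let $W_L$ be the normalization of $W_0$ in $L$, and let $H_0$ be the pull-back of $H$ from $W_0$. We measure degrees and slopes on $W_L$ by
\[\deg\Delta=(\Delta\cdot H_0^{s-1})/(H_0^s),\]
which is unchanged by extension of $L$. If $Y$ is a projective $k$-variety, a point $y\in Y(L)$ is a rational map $W_L\dashrightarrow Y$ defined in codimension one. For a Cartier divisor $\Delta$ on $Y$, we set $h_\Delta(y)=\deg y^*\Delta$. This is the usual Weil height. It is invariant under $\Gal(\overline F/F)$, and non-negative when $\Delta$ is effective and avoids $y$. On projective space we write $h=h_H$, so that $h(x_n)=d^{-n}$.

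We need the next few statements only for most $n$, and ultrafilters are a convenient way to say so. The shift $S$ acts on the compact space of non-principal ultrafilters on $\mathbb N$, with $\lim_{S\cU}a_n=\lim_\cU a_{n+1}$. Let $\nu$ be a weak limit point of the uniform measures on $\{1,\dots,M\}$ as $M\to\infty$. It is an $S$-invariant probability measure on this space. The use of recurrence below follows an idea of Gignac \cite{gignac}.

\begin{lemma}\label{lem:good}
For $\nu$-almost every $\cU$, the following hold.
\begin{enumerate}
\item[(i)] For each $m$ and each proper closed $\Sigma\subseteq J^m$ over $k$, the $m$-jet of $W_n$ at $x_n$ lies outside $\Sigma$ for $\cU$-almost all $n$.
\item[(ii)] We have $\lim_\cU d^n\mu_{\max}(T_{\overline{W}_n})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cZ_m(\cU)$ be the smallest closed subset of $J^m$ containing the jet for $\cU$-almost all $n$. It is irreducible, and is a Borel function of $\cU$ with countably many values. By Poincar\'e recurrence, for almost every $\cU$ and each $m$, there is a $j\geq 1$ with $\cZ_m(S^j\cU)=\cZ_m(\cU)$. For $m=0$, this shows that $\cZ_0(\cU)$ is periodic. It contains some $W_n$, so one of its images contains $W_0$, and hence $\cZ_0(\cU)=\PP^N$. For $m\geq 1$, it follows that $\cZ_m(\cU)$ dominates $\PP^N$ and is mapped into itself by $f^j$. Lemma~\ref{lem:jets} gives (i).

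The quantity in (ii) is non-negative, as $\omega(W_n)\leq 0$. Suppose that it exceeds $\epsilon>0$ for $\cU$-almost all $n$. The maximal destabilizing subsheaf $\cF$ of $T_{\overline W_n}$ is then a foliation, and $-K_\cF\cdot H^{s-1}\geq\epsilon H^s$ for the hyperplane class $H$ of $W_n$. Miyaoka's bend-and-break theorem for foliations, in the form \cite[Corollary~2.28]{spicer} and applied on a resolution, gives through a general point a rational curve of degree at most
\[2sH^s/(-K_\cF\cdot H^{s-1})\leq 2s/\epsilon.\]
So at a general point, the germ of $W_n$ contains a smooth arc from a fixed finite-dimensional algebraic family. Containing a given arc imposes at least $m(N-s)$ conditions on an $m$-jet. For large $m$, this contradicts (i).
\end{proof}

Call $\cU$ \emph{good} if it and all its shifts satisfy Lemma~\ref{lem:good}. For such $\cU$, let $\KK$ be the ultrapower of $\overline F$. Then $x=(x_n)\in\PP^N(\KK)$ is generic over $k$. Let $C_j\subseteq\PP^N(\KK)$ be the finite set of points $a=(a_n)$ with $a_n$ conjugate to $x_n$ over $k(x_{n-j})$. Each is generic, and satisfies $f^j(a)=f^j(x)$.

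Let $Y$ be a smooth projective model of the field $k(C_j)$ on which each $a\in C_j$ defines a morphism $\pi_a:Y\to\PP^N$. Let $R_a\sim K_Y+(N+1)\pi_a^*H$ be the ramification divisor of $\pi_a$. The generic point of $Y$ is represented by points $y_n\in Y(L_n)$, where $L_n$ is the Galois closure of $k(x_n)/k(x_{n-j})$. For a divisor $\Delta$ on $Y$, put
\[\gamma(\Delta)=\lim_\cU d^nh_\Delta(y_n).\]
This is non-negative on effective divisors and equals $1$ on the big classes $\pi_a^*H$, so it is always finite.

\begin{lemma}\label{lem:vojta}
We have $\gamma(K_Y)\leq 0$, and hence $\gamma(R_a)\leq N+1$ for all $a\in C_j$.
\end{lemma}

\begin{proof}
Write $W'=W_{L_n}$ and $\mu=\mu_{\max}(T_{\overline W_{n-j}})$. Since $T_{\overline W_{n-j}}$ has non-negative degree, $\mu_{\max}(\Omega_{\overline W_{n-j}})\leq(s-1)\mu$. The ramification divisor of $\overline W_n\to\overline W_{n-j}$ has degree
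\[\deg K_{\overline W_n}-\deg K_{\overline W_{n-j}}\leq s\mu.\]
The different of a compositum divides the product of the differents, so the ramification divisor of $W'\to\overline W_{n-j}$ has degree at most $d^{Nj}s\mu$. Therefore
\begin{equation}\label{eq:slope}
\mu_{\max}(\Omega_{W'})\leq(1+d^{Nj})s\mu,
\end{equation}
and the right side is $o(d^{-n})$ along $\cU$.

We now use a theorem of Demailly \cite[\S 2]{demailly}. If $M$ is a $\QQ$-divisor on a smooth projective variety $Y$ and $K_Y+M$ is big, then for some $m$, $w$, and $c>0$ with $cM$ integral, there is a non-zero section
\[\Theta\in H^0\big(Y,E_{m,w}\Omega_Y\otimes\cO(cM)\big).\]
Here $E_{m,w}\Omega$ is the bundle of Green--Griffiths jet differentials of order $m$ and weight $w$. It has a filtration with graded pieces $S^{l_1}\Omega\otimes\dots\otimes S^{l_m}\Omega$, where $\sum il_i=w$. We take $M=\epsilon\pi_x^*H-K_Y$, with $\epsilon>0$ rational.

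Every immersed arc lies in a smooth $s$-dimensional germ. So the $m$-jets of such germs on which $\Theta$ vanishes identically form a proper closed set, and its image under $\pi_x$ (on the \'etale locus) is not dense in $J^m$. By Lemma~\ref{lem:good}(i), $y_n^*\Theta\neq 0$ for $\cU$-almost all $n$. This section is regular outside a subset of codimension at least two in $W'$. Passing to a graded piece, we obtain
\[-c\,h_M(y_n)\leq w\max\{0,\mu_{\max}(\Omega_{W'})\}.\]
By \eqref{eq:slope} we have $\gamma(M)\geq 0$, that is, $\gamma(K_Y)\leq\epsilon$.
\end{proof}

The functional $\gamma$ may charge divisors which are contracted by the maps $\pi_a$. To handle these we show that the normalized pull-backs of a divisor nearly repeat, uniformly in the valuation. The use of multiplier ideals to approximate valuations is borrowed from \cite{els}.

\begin{lemma}\label{lem:valuations}
Let $D$ be a non-zero effective divisor on $\PP^N$, and write $\lambda_t(v)=d^{-t}v(f^{t*}D)$. Given $\epsilon>0$ and $j\geq 1$, there are non-empty finite sets $I,I'\subseteq\mathbb N$, with $d^{-\min I}\leq\epsilon$ and $\min I'\geq\max I+j$, such that
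\[\avg_{t\in I,\ t'\in I'}|\lambda_t(v)-\lambda_{t'}(v)|\leq\epsilon A(v)\]
for every divisorial valuation $v$.
\end{lemma}

\begin{proof}
Let $\delta$ be the degree of $D$, and let $c\geq 2/\epsilon$ be a power of $d$. For $d^t\geq c$, put $\cJ_t=\cJ(cd^{-t}f^{t*}D)$. By (J1), and by (J3) with $l=d^t/c$,
\[c\lambda_t(v)-A(v)\leq v(\cJ_t)\leq c\lambda_t(v).\]
By (J2), $\cJ_t$ is generated by a subspace $U_t$ of the fixed space $H^0(\PP^N,\cO(c\delta))$.

Choose an infinite set of indices for which $U=\sum U_t$ has the least possible dimension, say $M$. A proper subspace of $U$ then contains $U_t$ for only finitely many of these indices. Pass to a subsequence $T$ in which no $U_t$ lies in a proper subspace of $U$ spanned by some of its predecessors. Then any $M$ terms span $U$.

Given $v$, let $v(U)$ be the least order of vanishing of an element of $U$. The elements of larger order form a proper subspace, so $v(\cJ_t)=v(U)$ for all but fewer than $M$ values of $t\in T$. If neither $t$ nor $t'$ is one of the exceptions, then $|\lambda_t(v)-\lambda_{t'}(v)|\leq A(v)/c$. In all cases $0\leq\lambda_t(v)\leq\delta A(v)$, since a hypersurface of degree $b$ has log canonical threshold at least $1/b$. It now suffices to take $I,I'\subseteq T$, suitably far out, each with at least $4M\delta/\epsilon$ elements.
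\end{proof}

We apply this to a divisor built from $Z$. Say that a prime divisor $E$ has \emph{level} $i-j$ if $f^i(E)=f^j(Z)$. When such $i$ and $j$ exist, the level is well defined, since $Z$ is not preperiodic. Replacing $Z$ if necessary, we assume that no critical component has positive level. If $E$ has a level, let $e(E)$ be the ramification index of $f^i$ along $E$ for all large $i$. Put
\[D=\sum_{E\text{ of level }0}(e(E)-1)E.\]
This is a finite sum, and it includes $Z$. As $f$ is unramified at positive levels,
\[D_t:=f^{t*}D=\sum_{E\text{ of level }t}(e(E)-1)E\qquad(t\geq 0).\]
Choose $\phi\in k(\PP^N)$ with divisor $D_1-dD$, and let $\phi_i=\phi\circ f^i$. For $u=(u_n)\in\KK$, write $h_\cU(u)=\lim_\cU d^nh(u_n)$.

\begin{lemma}\label{lem:ratio}
For $\nu$-almost every $\cU$, we have $h_\cU(\phi_i(a)/\phi_i(x))=0$ for all $i,j\geq 0$ and all $a\in C_j$.
\end{lemma}

\begin{proof}
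For $z,z'\in\PP^N(\overline F)$ outside $D$, let $\eta(z,z')=\deg|z^*D-z'^*D|$, where the absolute value is taken coefficient by coefficient. Fix $j\geq 1$, and let $\theta_n$ be $d^n$ times the average of $\eta(x_n,x')$ over the conjugates $x'$ of $x_n$ over $k(x_{n-j})$. We set $\theta_n=0$ if $x_n\in D$. This sequence is bounded, and we write $\theta(\cU)=\lim_\cU\theta_n$. Since
\[h\big(\phi_i(z)/\phi_i(z')\big)\leq\eta(f^{i+1}(z),f^{i+1}(z'))+d\,\eta(f^i(z),f^i(z')),\]
and $\nu$ is invariant, it suffices to show that $\int\theta\,d\nu=0$.

Take $I$ and $I'$ from Lemma~\ref{lem:valuations}, and let $l=\max I+j$. Let $\cU$ be good, and form $Y$ from $C_l$. For $t\in I$, let $\mathcal C_t$ be the set of pairs $(a,b)\in C_l^2$ with $f^{t+j}(a)=f^{t+j}(b)$, and for such a pair put
\[\Delta_{t,a,b}=d^{-t}\,|\pi_a^*D_t-\pi_b^*D_t|.\]
By Galois theory, $a$ and $b$ are each uniformly distributed on $C_l$ as $(a,b)$ runs over $\mathcal C_t$. For the same reason, the average of $\eta(f^t(a_n),f^t(b_n))$ over $\mathcal C_t$ is $d^{t-n}\theta_{n-t}$. Hence
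\begin{equation}\label{eq:theta}
\theta(S^{-t}\cU)\leq\avg_{(a,b)\in\mathcal C_t}\gamma(\Delta_{t,a,b}).
\end{equation}
We claim that, as divisors on $Y$,
\begin{equation}\label{eq:claim}
\avg_{t\in I}\ \avg_{(a,b)\in\mathcal C_t}\Delta_{t,a,b}\leq 4\epsilon\avg_{a\in C_l}R_a.
\end{equation}
Let $\Gamma\subseteq Y$ be a prime divisor. Since $f^l\circ\pi_a$ does not depend on $a$, either all the $\pi_a$ contract $\Gamma$ or none does.

Suppose that none does, and let $(a,b)\in\mathcal C_t$. Either both or neither of $E=\pi_a(\Gamma)$ and $E'=\pi_b(\Gamma)$ has level $t$. If neither does, then $\ord_\Gamma\Delta_{t,a,b}=0$. If both do, let $\rho$ and $\rho'$ be the ramification indices of $\pi_a$ and $\pi_b$ along $\Gamma$. Then $\rho e(E)=\rho'e(E')$, so
\[d^t\ord_\Gamma\Delta_{t,a,b}=|\rho(e(E)-1)-\rho'(e(E')-1)|=|\rho-\rho'|\leq\ord_\Gamma(R_a+R_b).\]
As $d^{-t}\leq\epsilon$, this gives \eqref{eq:claim} at $\Gamma$.

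Suppose instead that $\Gamma$ is contracted. Then $v_a=\ord_\Gamma\circ\,\pi_a^*$ is divisorial, and $\ord_\Gamma R_a\geq 1$. So
\[A(v_a)=1+\ord_\Gamma R_a\leq 2\ord_\Gamma R_a.\]
For $(a,b)\in\mathcal C_t$ and $t'\in I'$, we have $t'\geq t+j$, and so $\lambda_{t'}(v_a)=\lambda_{t'}(v_b)$. Therefore
\[\ord_\Gamma\Delta_{t,a,b}=|\lambda_t(v_a)-\lambda_t(v_b)|\leq|\lambda_t(v_a)-\lambda_{t'}(v_a)|+|\lambda_t(v_b)-\lambda_{t'}(v_b)|.\]
Averaging and applying Lemma~\ref{lem:valuations} completes the proof of \eqref{eq:claim}.

By \eqref{eq:theta}, \eqref{eq:claim}, and Lemma~\ref{lem:vojta}, the average of $\theta(S^{-t}\cU)$ over $t\in I$ is at most $4\epsilon(N+1)$. The set $I$ does not depend on $\cU$, so $\int\theta\,d\nu\leq 4\epsilon(N+1)$, and $\epsilon$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:constant}
For $\nu$-almost every $\cU$, every $u\in\KK$ which is algebraic over $k(x)$ and has $h_\cU(u)=0$ lies in $k$.
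\end{lemma}

\begin{proof}
For good $\cU$, let $\cL$ be the algebraic closure of $k(x)$ in $\KK$, and let $\cL_0\subseteq\cL$ consist of the elements with $h_\cU=0$. By the usual height inequalities, $\cL_0$ is an algebraically closed field. Its transcendence degree over $k$ is less than $N$, since $d^nh(x_n)=1$.

For a $k$-subvariety $T\subseteq\PP^N\times\mathbb A^\tau$ of dimension $N$ dominating both factors, let $\mathcal E_T$ be the set of good $\cU$ such that $(x,u)\in T$ for some $u\in\cL_0^\tau$. This set is measurable, being given by the condition
\[\lim_\cU d^n\inf\{h(u):(x_n,u)\in T\}=0.\]
The field $\cL_0$ has transcendence degree at least $\tau$ exactly when $\cU$ lies in one of these countably many sets. Let $\tau$ be the largest transcendence degree occurring with positive measure, and suppose that $\tau>0$. By recurrence, there are $T$, $j\geq 1$, and $\cU$ with transcendence degree $\tau$, such that $\cU$ and $S^{-j}\cU$ both lie in $\mathcal E_T$.

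Reindexing identifies the fields attached to $S^{-j}\cU$ with $\cL_0\subseteq\cL$, and replaces $x$ by $f^j(x)$. So there are transcendence bases $u$ and $u'$ of $\cL_0$ such that $(x,u)$ and $(f^j(x),u')$ are both generic points of $T$. Hence some $k$-automorphism $\sigma$ of $\cL$ has $\sigma(x)=f^j(x)$ and $\sigma(\cL_0)=\cL_0$.

Let $\mathcal G$ be the stabilizer of $\cL_0$ in $\Gal(\cL/k(x))$. It contains $\Gal(\cL/k(x,u))$, so its fixed field $\mathcal M$ is finite over $k(x)$. Since $\sigma^{-1}\mathcal G\sigma\subseteq\mathcal G$, we have $\sigma(\mathcal M)\subseteq\mathcal M$. The orbits of $\mathcal G$ on $\cL_0$ are finite, so the $\sigma$-stable subfield $\mathcal M\cap\cL_0$ has transcendence degree $\tau$. This makes $f$ virtually fibred, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
By Lemmas~\ref{lem:ratio} and~\ref{lem:constant}, for almost every $\cU$ we have
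\begin{equation}\label{eq:scalars}
\phi_i(a)/\phi_i(x)\in k^*\qquad\text{for all }i,j\geq 0\text{ and }a\in C_j.
\end{equation}
Let $\Sigma_M\subseteq\GG_m^{M+1}$ be the closure of the image of $\Phi_M=(\phi_0,\dots,\phi_M)$, and let $T_M\subseteq\GG_m^{M+1}$ be its stabilizer. The $\phi_i$ generate a non-constant $f^*$-stable field, which must have transcendence degree $N$. So $\Phi_M$ is generically finite onto $\Sigma_M$ for large $M$, and we consider only such $M$.

We claim that some $T_M$ is finite. Let $\mathcal N_M\subseteq k(\PP^N)$ be the field of functions on $\Sigma_M$ invariant under the identity component $T_M^0$. It has transcendence degree $N-\dim T_M$. Forgetting either the last or the first coordinate maps $\Sigma_{M+1}$ dominantly to $\Sigma_M$, and so maps $T^0_{M+1}$ into $T^0_M$. Thus $\mathcal N_{M+1}$ contains both $\mathcal N_M$ and $f^*\mathcal N_M$. The union of these fields is $f^*$-stable, so has transcendence degree $0$ or $N$. In the first case each $\Sigma_M$ is a coset of an $N$-dimensional torus, so a non-trivial monomial in the $\phi_i$ is constant. This is impossible, as the divisors $D_{i+1}-dD_i$ are linearly independent. The second case proves the claim.

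Fix $M$ with $T_M$ finite. For $a\in C_j$, both $\Phi_M(a)$ and $\Phi_M(x)$ are generic points of $\Sigma_M$, so by \eqref{eq:scalars} their ratio lies in $T_M$. Hence $\#C_j\leq\#T_M\cdot\deg\Phi_M$ for all $j$ and almost every $\cU$.

On the other hand, $\#C_j=\lim_\cU\deg(W_n/W_{n-j})$, and \eqref{eq:degree} gives $\deg(W_n/W_0)\gg d^{sn}$. By the definition of $\nu$,
\[\int\log\#C_j\,d\nu=j\int\log\#C_1\,d\nu\geq js\log d.\]
For large $j$ this is a contradiction.
\end{proof}

\section{Proofs of the other results}

Since $f$ is finite and flat, every component of $f^{-1}(V)$ maps onto $V$. The components of the sets $f^{-n}(V)$ therefore form a locally finite rooted tree, whose infinite paths are the branches with $V_0=V$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume (a), and let $V$ be as in (b). By Theorems~\ref{th:thin} and~\ref{th:flat}, no branch above $V$ is thin. If $V$ were not eventually stable, K\"onig's lemma would give a branch with $f^{-1}(V_n)$ reducible for infinitely many $n$. At each such step $\deg(V_{n+1}/V_n)<d^N$, so that branch would be thin.

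Conversely, suppose that $f$ is virtually fibred. We may take $X$ normal and $\pi$ finite, so that $g$ is a finite morphism. No non-constant rational function is invariant under $f$, by comparing degrees, so a very general point of $\PP^N$ has a Zariski dense forward orbit \cite{amerikcampana}. Choose $z_0\in X$ above such a point, and generic over a countable algebraically closed field of definition $k$. Choose $z_n$ with $g(z_{n+1})=z_n$, and let $\Lambda_n$ be the closure of the component through $z_n$ of the fibre of $p$. Then $g(\Lambda_{n+1})=\Lambda_n$, so the varieties $V_{jn}=\pi(\Lambda_n)$ belong to a branch. They are conjugate over $k$, so have equal degrees, and the branch is thin by \eqref{eq:degree}. Each $V_n$ contains a $k$-generic point, so $f$ is \'etale above its general point. It follows that $f^{-1}(V_n)$ is reducible for infinitely many $n$. Thus $V_0$ is not eventually stable, although it has positive dimension and contains a point with a dense orbit.
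\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Let $V_n$ be the Zariski closure of $P_n$ over $\CC$. This branch is not thin, by Theorems~\ref{th:thin} and~\ref{th:flat}, so $[\CC(P_n):\CC(P_0)]\gg d^{Nn}$. As $K$ is finite over a purely transcendental extension of $\CC(P_0)$, we also have $[K(P_n):K]\gg d^{Nn}$. Each step has degree at most $d^N$, so only finitely many can have smaller degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Fakhruddin \cite{fakhruddin} has shown that such an $f$ has no preperiodic subvarieties other than points and $\PP^N$. In particular it is not post-critically finite. Suppose that it is virtually fibred, with $X$ and $g$ as in the proof of Theorem~\ref{th:main}. The periodic points of $f$, and hence of $g$, are Zariski dense. So there is a periodic point of $g$ at which $X$ is smooth and $p$ is a smooth morphism. The germ of the fibre of $p$ at this point is preserved by an iterate of $g$, and its closure maps to a periodic subvariety of $\PP^N$ of intermediate dimension. This is impossible, so Theorem~\ref{th:main} applies.
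\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
The components of geometric genus at most $1$ form a subtree of the tree above $C$, and by Theorem~\ref{th:flat} it has no infinite path. So for some $n_0$, every component of $f^{-n_0}(C)$ has genus at least $2$. By Faltings' theorem, $f^{-n_0}(C)$ has finitely many $K$-rational points. The iterated preimages of these points have bounded canonical height, so only finitely many of them, say $M$, are $K$-rational. Any $P\in C(K)$ then has at most $M+\sum_{n<n_0}d^{Nn}$ iterated preimages in $\PP^N(K)$.
\end{proof}

\end{document}
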